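\documentclass[11pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[K\"ahler metrics of negative scalar curvature]{K\"ahler metrics of negative scalar curvature on manifolds with pseudoeffective canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q15, 32W20, 35J60, 53C55}
\keywords{Negative scalar curvature, pseudoeffective canonical bundle, Abreu's equation, linearized Monge-Amp\`ere equation, Aleksandrov-Bakelman-Pucci estimate}

\begin{abstract}
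If the canonical class of a compact K\"ahler manifold is pseudoeffective and nonzero, then every K\"ahler metric on it has negative total scalar curvature. We prove that every K\"ahler class then contains a metric whose scalar curvature is negative at every point, with explicit two-sided bounds. Earlier results required a nef canonical class, or treated special classes on blow-ups. As a consequence, a projective manifold is non-uniruled if and only if every K\"ahler class on every smooth projective birational model contains a metric of nonpositive scalar curvature. We also exhibit ruled surfaces which have K\"ahler classes of negative total scalar curvature but no K\"ahler metric of nonpositive scalar curvature.
\end{abstract}
\maketitle

\section{Introduction and the main result}

This paper concerns the sign of the scalar curvature in a fixed K\"ahler class. Let $X$ be a compact connected K\"ahler manifold of complex dimension $n\geq 2$. We write $dd^c=\sqrt{-1}\,\p\bar\p$. The Ricci form of a volume form $\Omega$ is $\Ric(\Omega)=-dd^c\log\Omega$, and the scalar curvature of a K\"ahler form $\omega$ is
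$$S(\omega)=\tr_\omega \Ric(\omega^n),$$
which is half of the Riemannian scalar curvature. Let $\kappa=2\pi c_1(K_X)\in H^{1,1}(X,\R)$ be the canonical class. If $\omega$ lies in the K\"ahler class $\gamma$, then
\begin{equation}\label{total}
\int_X S(\omega)\,\omega^n=-n\,\kappa\cdot\gamma^{n-1}.
\end{equation}

A class is \emph{pseudoeffective} if it contains a closed positive $(1,1)$-current. If $\kappa$ is pseudoeffective and nonzero, then (\ref{total}) is negative for every $\gamma$. Apart from the manifolds with $\kappa=0$, this hypothesis covers all manifolds of nonnegative Kodaira dimension and, by Boucksom-Demailly-P\u aun-Peternell \cite{BDPP}, all projective manifolds that are not uniruled. It is natural to ask whether the sign of (\ref{total}) can be realized pointwise.

\medskip
\noindent{\bf Problem.} {\it Suppose that $\kappa$ is pseudoeffective and nonzero. Does $X$ carry a K\"ahler metric of negative scalar curvature? Does every K\"ahler class contain one?}
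\medskip

Outside the K\"ahler category such questions are well understood. Every closed manifold of dimension at least three has a Riemannian metric of negative scalar curvature \cite{Au70}. A compact complex manifold has a Hermitian metric of negative Chern scalar curvature exactly when its anticanonical bundle is not pseudoeffective \cite{Yang}. These results use conformal changes, which destroy the K\"ahler condition. Within a K\"ahler class, one has to solve a fourth order nonlinear differential inequality for a single potential. The corresponding problem for the positive sign goes back to Yau \cite{Y74}; see Heier-Wong \cite{HW}, Brown \cite{Br} and the recent variational characterization of Sha \cite{Sha}.

For the negative sign, the known results are as follows.
\begin{itemize}
\item If $\kappa$ contains a smooth semipositive form, then Yau's theorem \cite{Y78} gives a metric with $\Ric\leq 0$ in every K\"ahler class. If $K_X$ is ample, it gives $\Ric<0$. This approach is limited to nef $\kappa$.
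\item If $\kappa$ is nef and $\gamma$ is K\"ahler, then $\kappa+\varepsilon\gamma$ contains a metric of constant scalar curvature for small $\varepsilon>0$. This is due to Jian-Shi-Song \cite{JSS} for semiample $K_X$, and to Sj\"ostr\"om Dyrefelt \cite{SD} and Song \cite{So} in general.
\item Metrics of negative scalar curvature can be lifted to blow-ups, in classes where the exceptional divisors are small. See Arezzo-Pacard \cite{AP} and Brown \cite{Br} for points. For constant scalar curvature, see Boucksom-Jonsson-Trusiani \cite{BJT}, who treat submanifolds and certain resolutions of singularities.
\end{itemize}
To our knowledge, the second question in the Problem was open already for non-minimal surfaces of general type, and the first for threefolds of general type.

\subsection{The main result}
We answer both questions affirmatively in all dimensions.

\begin{thm}\label{mainthm}
Let $\gamma$ be a K\"ahler class on $X$, and let $a\geq 0$ and $b$ be real numbers such that
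\begin{itemize}
\item[(A)] $\kappa-a\gamma$ is pseudoeffective and nonzero;
\item[(B)] $b\gamma-\kappa$ is a K\"ahler class.
\end{itemize}
Then $\gamma$ contains a smooth K\"ahler metric whose scalar curvature satisfies
$$-nb<S<-na\qquad\text{on } X.$$
In particular, if $\kappa$ is pseudoeffective and nonzero, then every K\"ahler class on $X$ contains a metric of negative scalar curvature.
\end{thm}

The last assertion is the case $a=0$, since (B) holds for all large $b$. The theorem leads to a characterization of uniruledness by scalar curvature.

\begin{cor}\label{bircor}
For a projective manifold $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is not uniruled;
\item[(ii)] on every projective manifold birational to $X$, every K\"ahler class contains a metric with $S\leq 0$.
\end{itemize}
\end{cor}

We now describe the equation that produces the metrics. Fix K\"ahler forms $\omega\in\gamma$ and $\chi\in b\gamma-\kappa$. By the $dd^c$-lemma, there is a smooth positive volume form $\Omega$ with
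$$\Ric(\Omega)=\chi-b\omega.$$
For $\omega_u:=\omega+dd^cu>0$, we write $\tr_u$ for the trace with respect to $\omega_u$ and $\Delta_u=\tr_u dd^c$. Set $m=b-a$. Since $m\gamma=(\kappa-a\gamma)+[\chi]$, we have $m>0$, and hence $b>0$. Fix a smooth nonincreasing function $H:\R\to\R$ such that, for some small $\delta>0$,
\begin{equation}\label{Hdef}
H(s)=nm\quad\text{for } s\leq 0,\qquad H(s)=1-s\quad\text{for } s\geq 1-\delta.
\end{equation}
For $t\in[0,1]$, consider the system
\begin{equation}\label{system}
\omega_u^n=e^{w+bu}\,\Omega,\qquad \Delta_u w=t\tr_u\chi-H(w),\qquad \omega_u>0.
\end{equation}
It couples a Monge-Amp\`ere equation for $u$ with a linearized Monge-Amp\`ere equation for $w$. The first equation gives $\Ric(\omega_u^n)=\chi-b\omega_u-dd^cw$, so that
\begin{equation}\label{Sform}
S(\omega_u)=\tr_u\chi-\Delta_uw-nb.
\end{equation}
Thus, when $t=1$, the second equation says that $S(\omega_u)=H(w)-nb\leq -na$.

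Theorem \ref{mainthm} will follow by degree theory from the next estimate.

\begin{thm}\label{keythm}
Assume (A), (B) and $a\geq 0$. For each $k\geq 0$, every smooth solution of (\ref{system}) satisfies
$$\|u\|_{C^k(X)}+\|w\|_{C^k(X)}\leq C_k,\qquad \omega_u\geq C_0^{-1}\omega,$$
where $C_k$ depends only on $k, X,\omega,\chi,\Omega,a,b$ and $H$, and not on $t\in[0,1]$.
\end{thm}

\subsection{Optimality of the assumptions}
Pseudoeffectivity of $\kappa$ cannot be replaced by negativity of the total scalar curvature, even if we allow the K\"ahler class to change.

\begin{rem}\label{ruled}
Let $\Sigma$ be a compact Riemann surface of genus $g\geq 2$, and let $L\to\Sigma$ be a holomorphic line bundle of degree $d$, where $g-1\leq d<2g-2$. Then $X=\mathbb P(\mathcal O\oplus L)$ has K\"ahler classes of negative total scalar curvature, but it carries no K\"ahler metric with $S\leq 0$.
\end{rem}

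\begin{rem}\label{aneg}
Theorem \ref{mainthm} is false without the assumption $a\geq 0$. It then fails on the blow-up of $\mathbb P^2$ at a point.
\end{rem}

Nor can we ask for constant scalar curvature in Theorem \ref{mainthm}. Ross \cite{Ro} found surfaces with ample canonical bundle on which some K\"ahler classes contain no such metric. We do not determine here which K\"ahler classes on a uniruled manifold contain metrics of negative scalar curvature.

\subsection{On the proof of the a priori estimates}
Our determinant bound has a precedent in Le's work \cite{Le} on the second boundary value problem for the prescribed affine mean curvature and Abreu's equations. The decisive step there is an upper bound for the Hessian determinant, obtained from the equation satisfied by the Legendre transform $u^*$. For Abreu's equation, this dual equation reads
$$(u^*)^{ij}\,(\log\det D^2u^*)_{ij}=f.$$
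Le regards it as a second order equation for the logarithm of the determinant. He applies the Aleksandrov-Bakelman-Pucci (ABP) maximum principle to it, starting from the prescribed boundary values. No control on the ellipticity of the coefficients is needed.

Up to a negative factor, the left hand side of the dual equation is the scalar curvature of the K\"ahler metric with potential $u^*$ on a tube domain. Formula (\ref{Sform}) is its counterpart on $X$. On a closed manifold, however, there are no boundary values to start from. On the other hand, we are free to choose the right hand side, as long as it has the correct sign. We use this freedom to create a substitute for the boundary.

The term $H(w)$ acts as a penalization in an obstacle problem and forces $w\leq 1$. The set $\{w\geq 0\}$ then plays the role of the boundary, since $0\leq w\leq 1$ on it. Outside this set, $H(w)$ is constant, and the potential of a positive current in $\kappa-a\gamma$ gives a subsolution of the dual equation. The maximum principle yields a lower bound for the volume form, which bounds $\inf u$ because the total volume is fixed (Lemma \ref{inflem}). The ABP estimate, used as in B\l ocki's proof of the Calabi-Yau $C^0$ estimate \cite{Bl}, then bounds $\sup u$, and with it the determinant. Higher order estimates follow from the work of Chen-Cheng \cite{CC1, CC2}. The final degree argument is modeled on that of Trudinger-Wang \cite{TW05}.

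\section{Proof of the main theorem}

Until the end of the proof of Theorem \ref{keythm}, $(u,w)$ is a smooth solution of (\ref{system}) for some $t\in[0,1]$. Positive constants depending only on $X,\omega,\chi,\Omega,a,b$ and $H$ are denoted by $c$ and $C$.

The class of $m\omega-\chi$ is $\kappa-a\gamma$. By (A), there is a quasi-plurisubharmonic function $\psi\in L^1(X)$, fixed from now on, such that
\begin{equation}\label{psi}
m\omega-\chi+dd^c\psi\geq 0\quad\text{as currents},\qquad \psi\leq 0.
\end{equation}
We make no assumption on the singularities of $\psi$.

We first locate the maximum of $w$.

\begin{lem}\label{maxlem}
We have $0\leq\max_X w\leq 1$. In particular, $0\leq H(w)\leq nm$ on $X$.
\end{lem}

\begin{proof}
At a maximum point of $w$, we have $H(w)\geq t\tr_u\chi\geq 0$. By (\ref{Hdef}), this gives $\max w\leq 1$, and the bounds on $H(w)$ follow.

Suppose that $w<0$ everywhere. Then $H(w)\equiv nm$. Integrating the second equation in (\ref{system}) against $\omega_u^n$, we get $(m\gamma-t[\chi])\cdot\gamma^{n-1}=0$. However,
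$$(m\gamma-t[\chi])\cdot\gamma^{n-1}=(1-t)\,m\,\gamma^n+t\,(\kappa-a\gamma)\cdot\gamma^{n-1}>0,$$
because a nonzero positive current has positive mass. This is a contradiction.
\end{proof}

The next lemma is the key step. It is the only place where (\ref{psi}) and the sign of $a$ are used.

\begin{lem}\label{inflem}
Almost everywhere on $X$,
\begin{equation}\label{lowervol}
w+bu\geq \psi+b\inf_X u.
\end{equation}
Moreover, $|\inf_X u|\leq C$.
\end{lem}

\begin{proof}
Consider the upper semicontinuous function
$$v=t\psi-w-m\,(u-\inf_X u),$$
where $t\psi$ is understood to be $0$ if $t=0$. On the closed set $Z=\{w\geq 0\}$, which is nonempty by Lemma \ref{maxlem}, we have $v\leq 0$. On $X\setminus Z$, we have $H(w)=nm$. Using $\Delta_uu=n-\tr_u\omega$ and (\ref{psi}), we find that there
\begin{align*}
\Delta_uv&=t\Delta_u\psi-t\tr_u\chi+nm-m(n-\tr_u\omega)\\
&=(1-t)\,m\tr_u\omega+t\tr_u(m\omega-\chi+dd^c\psi)\geq 0
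\end{align*}
in the sense of distributions.

Let $\varepsilon>0$ and $v_\varepsilon=\max(v-\varepsilon,0)$. Then $v_\varepsilon$ is $\Delta_u$-subharmonic on $X\setminus Z$. It vanishes on $\{v<\varepsilon\}$, which is an open neighborhood of $Z$. Hence $\Delta_uv_\varepsilon\geq 0$ on all of $X$. Since $X$ is compact and connected, $v_\varepsilon$ is almost everywhere equal to a constant, and this constant is $0$. Letting $\varepsilon\to 0$, we obtain $v\leq 0$ almost everywhere. As $a\geq 0$ and $t\psi\geq\psi$, it follows that
$$w+bu=(w+mu)+au\geq t\psi+m\inf_X u+a\inf_X u\geq\psi+b\inf_X u.$$
This is (\ref{lowervol}).

Integrating the first equation in (\ref{system}) and using (\ref{lowervol}), we get
$$\int_X\omega^n=\int_Xe^{w+bu}\,\Omega\geq e^{b\inf u}\int_Xe^{\psi}\,\Omega.$$
The last integral is a fixed positive number and $b>0$, so $\inf u\leq C$. Finally, at a minimum point of $u$ we have $\omega_u\geq\omega$. By Lemma \ref{maxlem}, $\omega^n\leq e^{1+b\inf u}\,\Omega$ at this point, so $\inf u\geq -C$.
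\end{proof}

So far, the determinant is bounded from above only where $u$ is close to its minimum. This is enough for the ABP estimate, in which only such points enter.

\begin{lem}\label{suplem}
We have $\sup_X|u|\leq C$.
\end{lem}

\begin{proof}
Let $A=\{u\leq\inf u+1\}$. By Lemmas \ref{maxlem} and \ref{inflem},
\begin{equation}\label{detA}
\omega_u^n\leq C\omega^n\quad\text{on } A.
\end{equation}
We claim that $\int_A\omega^n\geq c$.

By compactness, there are fixed $r>0$ and $\sigma\in(0,1]$ with the following property. Each point of $X$ is the center of a holomorphic coordinate ball $B=\{|z|<r\}$ on whose closure $\omega$ is uniformly equivalent to the Euclidean metric, and $\omega=dd^c\rho$ with $\rho(0)=0$ and $\rho\geq\sigma|z|^2/r^2$. Take such a ball centered at a minimum point of $u$, and let
$$U=\rho+u-\inf u.$$
Then $U(0)=0$ and $U\geq\sigma$ on $\p B$.

Identify $\mathbb C^n$ with $\R^{2n}$. For $\xi\in\R^{2n}$ with $|\xi|<\sigma/r$, the function $U(z)-\xi\cdot z$ vanishes at $0$ and is positive on $\p B$. It therefore has an interior minimum point $z_\xi$, where
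$$DU(z_\xi)=\xi,\qquad D^2U(z_\xi)\geq 0,\qquad U(z_\xi)\leq \xi\cdot z_\xi\leq 1.$$
Since $\rho\geq 0$, the last inequality shows that $z_\xi\in A$. Thus the image under $DU$ of
$$\Gamma=\{z\in A\cap B: D^2U(z)\geq 0\}$$
contains the ball of radius $\sigma/r$. Where the real Hessian is nonnegative, it satisfies $\det D^2U\leq 4^n(\det U_{i\bar j})^2$; see \cite{Bl}. By (\ref{detA}), $\det D^2U\leq C$ on $\Gamma$. The area formula now gives
$$c\leq\int_\Gamma\det D^2U\leq C|\Gamma|,$$
which proves the claim.

Since $\tr_\omega dd^cu>-n$, Green's formula for the fixed metric $\omega$ gives $\int_X(\sup u-u)\,\omega^n\leq C$. Restricting this integral to $A$ and using the claim, we obtain $\sup u-\inf u-1\leq C$. The lemma follows from Lemma \ref{inflem}.
\end{proof}

We can now bound the determinant from both sides.

\begin{lem}\label{detlem}
We have $|w|\leq C$ and $C^{-1}\omega^n\leq\omega_u^n\leq C\omega^n$ on $X$.
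\end{lem}

\begin{proof}
By Lemmas \ref{maxlem} and \ref{suplem}, it suffices to bound $w$ from below. Choose $\Lambda$ such that $\Lambda\omega\geq\chi+\omega$. Since $H(w)\geq 0$, at a minimum point of $w+\Lambda u$ we have
$$0\leq\Delta_u(w+\Lambda u)\leq n\Lambda-\tr_u\omega\leq n\Lambda-n\left(\omega^n/\omega_u^n\right)^{1/n}.$$
Hence $w+bu\geq -C$ at this point. As $|u|\leq C$, we conclude that $w\geq -C$ on $X$.
\end{proof}

For the derivative estimates, we use the following theorem. It is the main a priori estimate of \cite{CC2}, and it extends the estimates of \cite{CC1} to variable right hand sides.

\begin{prop}[Chen-Cheng]\label{CCprop}
Let $(X,\omega)$ be a compact K\"ahler manifold, $f$ a smooth function and $\eta$ a smooth closed real $(1,1)$-form. Suppose that $\varphi$ and $F$ are smooth, $\omega_\varphi>0$, $\sup\varphi=0$, and
$$\omega_\varphi^n=e^F\omega^n,\qquad \Delta_\varphi F=-f+\tr_\varphi\eta.$$
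Then, for each $p<\infty$,
$$\|\varphi\|_{W^{4,p}(X)}+\|F\|_{W^{2,p}(X)}\leq C',$$
where $C'$ depends only on $(X,\omega)$, $p$, and upper bounds for $\|f\|_{L^\infty}$, $\|\eta\|_{L^\infty}$ and $\int_XFe^F\omega^n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{keythm}]
Let $h=\log(\Omega/\omega^n)$ and $F=w+bu+h$. By (\ref{system}),
$$\omega_u^n=e^F\omega^n,\qquad \Delta_uF=-\big(H(w)-nb\big)+\tr_u(t\chi-b\omega+dd^ch).$$
The function $H(w)-nb$ is bounded by Lemma \ref{maxlem}, and $|u|+|F|\leq C$ by Lemmas \ref{suplem} and \ref{detlem}. We apply Proposition \ref{CCprop} to $\varphi=u-\sup u$ with $p>2n$. By the Sobolev embedding, $u$ is bounded in $C^{3,\alpha}$ and $w$ is bounded in $C^{1,\alpha}$ for some $\alpha\in(0,1)$. Together with Lemma \ref{detlem}, this gives $C^{-1}\omega\leq\omega_u\leq C\omega$.

The second equation in (\ref{system}) is now uniformly elliptic, with coefficients and right hand side bounded in $C^{1,\alpha}$. The Schauder estimates bound $w$ in $C^{3,\alpha}$. Differentiating the first equation, we then bound $u$ in $C^{5,\alpha}$. Iteration gives the bounds of all orders.
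\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Fix $\alpha\in(0,1)$ and let $\mathcal B=C^{3,\alpha}(X)$. Since $b>0$, the theorem of Aubin and Yau \cite{Au78, Y78} gives, for each $w\in\mathcal B$, a unique $u=u[w]\in C^{5,\alpha}(X)$ with
$$\omega_u>0,\qquad\omega_u^n=e^{w+bu}\,\Omega.$$
The norm $\|u\|_{C^{5,\alpha}}$ and a positive lower bound for $\omega_u$ are controlled by $\|w\|_{\mathcal B}$. The linearized operator $\Delta_u-b$ is invertible, so $u[w]$ depends continuously on $w$.

For $t\in[0,1]$ and $\varepsilon\in[0,1/2]$, let $T_{t,\varepsilon}(w)$ be the unique solution $\tilde w$ of the linear equation
$$\Delta_u\tilde w-\tilde w=t\tr_u\chi-(1-\varepsilon)H(w)-w,\qquad u=u[w].$$
By the Schauder estimates, the map $(t,\varepsilon,w)\mapsto T_{t,\varepsilon}(w)\in\mathcal B$ is continuous and takes bounded sets to bounded subsets of $C^{5,\alpha}(X)$. It is therefore compact. A fixed point of $T_{t,\varepsilon}$ is smooth by elliptic regularity, and it satisfies
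\begin{equation}\label{fixed}
\omega_u^n=e^{w+bu}\,\Omega,\qquad\Delta_uw=t\tr_u\chi-(1-\varepsilon)H(w).
\end{equation}

For $\varepsilon=0$, this is (\ref{system}). By Theorem \ref{keythm}, there is an open ball $\mathcal O\subset\mathcal B$ which contains all fixed points of all the maps $T_{t,0}$. Thus the Leray-Schauder degree $\deg(I-T_{t,0},\mathcal O,0)$ is defined and independent of $t$.

We compute it at $t=0$. If $\Delta_uw=-H(w)$, then $H(w)\geq 0$ at a maximum point of $w$ and $H(w)\leq 0$ at a minimum point. Since $H>0$ on $(-\infty,1)$ and $H<0$ on $(1,\infty)$, this forces $w\equiv 1$. If $\|w-1\|_{L^\infty}<\delta$, then $H(w)+w\equiv 1$ by (\ref{Hdef}), and so $T_{0,0}(w)\equiv 1$. Hence $T_{0,0}$ has exactly one fixed point and is constant near it. By excision, the degree equals $1$.

In particular, $\deg(I-T_{1,0},\mathcal O,0)=1$. By compactness, $T_{1,\varepsilon}$ has no fixed point on $\p\mathcal O$ when $\varepsilon$ is small. By homotopy invariance, it has a fixed point in $\mathcal O$. We thus obtain a smooth solution of (\ref{fixed}) with $t=1$ and some $\varepsilon>0$.

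At a maximum point of $w$, we have $(1-\varepsilon)H(w)\geq\tr_u\chi>0$. Therefore $w<1$ and $0<H(w)\leq nm$ on $X$. By (\ref{Sform}),
$$S(\omega_u)=(1-\varepsilon)H(w)-nb,$$
and hence $-nb<S(\omega_u)\leq -na-\varepsilon nm<-na$.
\end{proof}

\section{Proofs of the Corollary and the Remarks}

\begin{proof}[Proof of Corollary \ref{bircor}]
Assume (i), and let $Y$ be a projective manifold birational to $X$. Then $Y$ is not uniruled, so $K_Y$ is pseudoeffective by \cite{BDPP}. If $c_1(K_Y)\neq 0$ in real cohomology, we apply Theorem \ref{mainthm}. Otherwise, every K\"ahler class on $Y$ contains a Ricci-flat metric \cite{Y78}. This proves (ii).

Now suppose that $X$ is uniruled, so that $K_X$ is not pseudoeffective. By \cite{BCHM}, $X$ is birational to a Mori fiber space. Thus there are a normal $\mathbb Q$-factorial projective variety $X'$ birational to $X$ and a surjective morphism $\pi:X'\to W$ onto a projective variety of dimension $e<n$, such that $-K_{X'}$ is $\pi$-ample. Let $D$ be an ample divisor on $W$. For large $j$, the divisor $A_j=-K_{X'}+j\pi^*D$ is ample, and
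$$K_{X'}\cdot A_j^{n-1}=-\binom{n-1}{e}\,j^e\,(-K_{X'})^{n-e}\cdot(\pi^*D)^e+O(j^{e-1})<0.$$
Fix such a $j$, and let $\mu:Y\to X'$ be a projective resolution. By the projection formula, $K_Y\cdot(\mu^*A_j)^{n-1}<0$. The class of $\mu^*A_j$ is nef, so there is a nearby K\"ahler class $\gamma$ with $K_Y\cdot\gamma^{n-1}<0$. By (\ref{total}), $\gamma$ contains no metric with $S\leq 0$, and (ii) fails.
\end{proof}

\begin{proof}[Proof of Remark \ref{ruled}]
Let $k=(2g-2)/d$, so that $1<k\leq 2$. Let $\omega_\Sigma$ be the metric of constant curvature $-k$ on $\Sigma$, which has area $2\pi d$. By the Calabi ansatz (see \cite{HS}), every K\"ahler class on $X$ contains a circle-invariant metric
$$\omega=x\,\omega_\Sigma+dx\wedge\vartheta,\qquad d\vartheta=\omega_\Sigma.$$
Here $\vartheta$ is a connection form, and the moment map $x$ has range $[x_0,x_1]$. The class is determined by the numbers $0<x_0<x_1$, which are arbitrary. The function $\Theta(x)=|dx|^2$ satisfies
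$$\Theta(x_0)=\Theta(x_1)=0,\qquad\Theta'(x_0)=2,\qquad\Theta'(x_1)=-2,$$
and the scalar curvature is given by $xS(\omega)=-k-\frac12(x\Theta)''$. The map $x$ pushes $\omega^2$ forward to a positive multiple of $x\,dx$. With $\ell=x_1-x_0$, integration by parts gives
\begin{equation}\label{moments}
\int_{x_0}^{x_1}S\,x\,dx=x_0+x_1-k\ell,\qquad\int_{x_0}^{x_1}(x-x_0)\,S\,x\,dx=\ell\Big(x_1-\frac{k\ell}{2}\Big).
\end{equation}
Since $k>1$, the first integral is negative when $x_0/x_1$ is small. Since $k\leq 2$, the second integral is positive in every class.

We show that this rules out all metrics with $S\leq 0$, including those that are not circle-invariant. Let $M$ be the Mabuchi functional of $[\omega]$, and let $E$ be the Monge-Amp\`ere energy, with $dE_u(\phi)=\int_X\phi\,\omega_u^2$. If $\bar S$ is the average scalar curvature, then $M_0=M-\bar SE$ satisfies
$$d(M_0)_u(\phi)=-\int_X\phi\,S(\omega_u)\,\omega_u^2.$$
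The gradient of $x$ is real holomorphic, and its flow $\Phi_s$ satisfies
$$\Phi_s^*\omega=\omega+dd^cu_s,\qquad u_s=2\int_0^s(x-x_0)\circ\Phi_{s'}\,ds'\geq 0\quad\text{for } s\geq 0.$$
By (\ref{moments}),
$$\frac{d}{ds}M_0(u_s)=-2\int_X(x-x_0)\,S(\omega)\,\omega^2$$
is a negative constant. Hence $M_0(u_s)\to-\infty$ as $s\to\infty$.

Suppose that $S(\omega_v)\leq 0$ for some K\"ahler potential $v$, normalized so that $v\leq 0$. Let $(\phi_r)_{0\leq r\leq 1}$ be the weak geodesic from $v$ to $u_s$. Since $u_s\geq v$, the comparison principle gives $\phi_r\geq v$, and thus $\dot\phi_0\geq 0$. Berman-Berndtsson \cite[Theorem 1.1 and Lemma 3.5]{BB} proved that $M$ is convex along this geodesic, with initial slope at least $\int_X\dot\phi_0\,(\bar S-S(\omega_v))\,\omega_v^2$. The energy $E$ is affine along it, with slope $\int_X\dot\phi_0\,\omega_v^2$. Therefore
$$M_0(u_s)-M_0(v)\geq-\int_X\dot\phi_0\,S(\omega_v)\,\omega_v^2\geq 0$$
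for all $s\geq 0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Remark \ref{aneg}]
Let $X$ be the blow-up of $\mathbb P^2$ at a point, and let $\gamma=-\kappa$. For $\varepsilon>0$, put $a=-1-\varepsilon$ and $b=-1+\varepsilon$. Then $\kappa-a\gamma=b\gamma-\kappa=\varepsilon\gamma$, so (A) and (B) hold. The conclusion of Theorem \ref{mainthm} would give metrics in $\gamma$ with $|S-2|<2\varepsilon$ for every $\varepsilon>0$. But the Futaki invariant of $\gamma$ is nonzero, so $\int_X(S-2)^2\,\omega^2$ has a positive lower bound over all K\"ahler metrics $\omega\in\gamma$, by Donaldson \cite{Do}.
\end{proof}

\end{document}
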